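\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf $L^2$-Betti numbers of locally compact groups and\\[0.5ex] tensor products of their tempered representations}
\end{center}
\begin{center}
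Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that if the $n$-th $L^2$-Betti number of a unimodular locally compact group $G$ is nonzero, then every tensor product of $n+1$ tempered representations of $G$ shares a nonzero subrepresentation with the regular representation. No geometric or finiteness assumption is made. The proof rests on a uniform lower bound for the size of the orbit space of a product of $n+1$ amenable actions. We also obtain an $L^{1+\eps}$-estimate of Kunze--Stein type and the growth estimate $|A^3| \geq c\,|A|^{1+1/n}$ for all compact sets $A$ containing a fixed compact set. When $G$ is countable, the $(2n+2)$-th power of every Poisson boundary has a dissipative part.
\end{abstract}

\section{Introduction}

The $L^2$-Betti numbers of a countable group were defined by Cheeger and Gromov \cite{CG86}, those of a probability measure preserving (pmp) equivalence relation by Gaboriau \cite{Ga02}, and those of a unimodular locally compact group $G$ by Petersen \cite{Pe11}. Kyed, Petersen and Vaes \cite{KPV15} proved that the numbers $\beta^n_{(2)}(G)$ can be computed on a cross section of any free ergodic pmp action. They deduced that all of them vanish if $G$ has a noncompact amenable closed normal subgroup.

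Much less is known about what a \emph{nonzero} $L^2$-Betti number says about $G$, especially in degrees $n \geq 2$. For countable groups, it excludes infinite amenable subgroups that are normal in a weak sense \cite{BFS14}, and it excludes inner amenability \cite{TD26}. In this article we show that it forces $G$ to share two features with the noncompact simple Lie groups with finite center.
\begin{enumerate}
\item By the Kunze--Stein phenomenon \cite{KS60,Co78}, in the form given in \cite{CHH88}, the tempered representations of such a Lie group have a dense set of vectors with coefficients in $L^{2+\eps}$. A tensor product of two of them is therefore contained in a multiple of the regular representation.
\item Such a Lie group acts properly on generic tuples of sufficiently many boundary points.
\end{enumerate}
The classical proofs use the structure theory of the group. We derive versions of both statements from the single assumption $\beta^n_{(2)}(G) > 0$, with the number of tensor factors, or of boundary points, governed by $n$.

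Our method is the following. By \cite{KPV15}, the $L^2$-homology of $G$ is carried by a simplicial complex on an invariant random subset of $G$. We subdivide this complex barycentrically and move the barycenters of the $i$-simplices to points of a Poisson process on the $i$-th of $n+1$ given $G$-spaces. The $L^2$-homology survives, so many $n$-simplices must remain distinct. Hence the product of the $G$-spaces has many orbits. We apply this to Maharam extensions and obtain integrability of matrix coefficients, with bounds that are uniform enough to pass to all tempered representations.

Bounding $L^2$-Betti numbers by nerves of random covers is an idea of Gromov, developed by Sauer \cite{Sa09}. The closest predecessors of our use of Poisson processes are in degree one, in the theory of cost. They are the work of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23}, the double recurrence criteria of Mellick \cite{Me23} and of Bevilacqua and Bowen \cite{BB25}, Khezeli's theorem on direct products \cite{Kh25}, and Slutsky's criterion in terms of product sets \cite{Sl26}. The case $n=1$ of Theorem \ref{thmB} and of Corollary \ref{corD}(1) belongs to that circle of ideas. To our knowledge, these two results are new for $n \geq 2$, and Theorems \ref{thmA} and \ref{thmC} are new for all $n \geq 1$, even for countable groups.

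\subsection{Notation and standing assumptions}

Throughout, $G$ is a unimodular locally compact second countable (lcsc) group, with a fixed Haar measure $A \mapsto |A|$ and left regular representation $\lambda$. Unitary representations are strongly continuous and nonzero. A representation is \emph{tempered} if it is weakly contained in $\lambda$. Two representations are \emph{disjoint} if they have no equivalent nonzero subrepresentations.

Measure spaces are standard, $\sigma$-finite and nonzero, and actions are Borel. A nonsingular action $G \actson (\Om,m)$ is \emph{amenable} if there are Borel functions $f_j : \Om \times G \to [0,\infty)$ with $\int_G f_j(\om,g)\,dg = 1$ for all $\om$ and
\begin{equation}\label{eq.reiter}
\lim_j \int_Q \int_U \int_G |f_j(x^{-1}\om,x^{-1}g) - f_j(\om,g)| \; dg\, dm(\om)\, dx = 0
\end{equation}
whenever $Q \subset G$ is compact and $m(U) < \infty$. This is equivalent to Zimmer's definition, see \cite{ADR00}. Amenability passes to extensions. Examples are Poisson boundaries and the spaces $G/H$ with $H$ closed and amenable \cite{Zi78}.

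Let $G \actson (\Om,m)$ be measure preserving and let $U \subset \Om$ be a Borel set of finite measure. We put
$$N_U(\om) := |\{g \in G \mid \om \in g U\}| \quad\text{and}\quad \ov(U) := \int_U \frac{dm}{\max(1,N_U)} \; .$$
The function $N_U$ is $G$-invariant. We call $\ov(U)$ the \emph{orbit volume} of $U$. If $G$ is countable with counting measure and acts with a fundamental domain, $\ov(U)$ is the measure of the image of $U$ in $\Om/G$. The action is \emph{conservative} if $\ov(U) = 0$ for all $U$, that is, if always $N_U = \infty$ a.e.\ on $U$. Products of $G$-spaces carry the diagonal action.

\subsection{Statement of the main results}

\begin{theoremletter}\label{thmA}
Let $G$ be a lcsc unimodular group with $\beta^n_{(2)}(G) > 0$. If $\pi_0,\ldots,\pi_n$ are tempered representations of $G$, then $\pi_0 \ot \cdots \ot \pi_n$ is not disjoint from $\lambda$.
\end{theoremletter}

For $n=1$ and $n=2$, the number $n+1$ cannot be lowered, see Appendix A. We do not know whether it is optimal for $n \geq 3$. Theorem \ref{thmA} is deduced from the following two results.

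\begin{theoremletter}\label{thmB}
Let $G$ be a lcsc unimodular group with $\beta^n_{(2)}(G) > 0$. There exist a compact set $K \subset G$ containing $e$ and a constant $c > 0$ with the following property. Let $G \actson (\Om_i,m_i)$, $i=0,\ldots,n$, be amenable measure preserving actions, and let $U_i, U_i' \subset \Om_i$ be Borel sets of finite measure with $K U_i \subset U_i'$. Then
\begin{equation}\label{eq.main}
\ov(U_0' \times \cdots \times U_n') \geq c \; m_0(U_0) \cdots m_n(U_n) \; .
\end{equation}
In particular, $G \actson \Om_0 \times \cdots \times \Om_n$ is not conservative.
\end{theoremletter}

For a nonsingular action $G \actson (\Om,m)$, we write $f \mapsto x \cdot f$ for the isometric action of $G$ on $L^1(\Om)$, and $\kappa$ for the Koopman representation on $L^2(\Om)$.

\begin{theoremletter}\label{thmC}
Let $G$ be a lcsc unimodular group with $\beta^n_{(2)}(G) > 0$. There exist a compact set $D \subset G$ with $|D| > 0$, a constant $\theta > 0$ and constants $C_p < \infty$, for $1 < p < \infty$, with the following property. Let $G \actson (\Om_i,m_i)$, $i=0,\ldots,n$, be amenable nonsingular actions and let $\mu_i \in L^1(\Om_i)$ be probability densities. Put
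$$w_i := \frac{1}{|D|} \int_D x \cdot \mu_i \; dx \quad\text{and}\quad w := w_0 \ot \cdots \ot w_n \; .$$
Then there is a Borel set $E \subset \Om_0 \times \cdots \times \Om_n$ with $\int_E w \geq \theta$ such that $F := 1_E \sqrt{w}$ satisfies
$$\bigl\| \, x \mapsto \langle \kappa(x) F, F \rangle \, \bigr\|_{L^p(G)} \leq C_p \quad\text{for all}\;\; 1 < p < \infty \; .$$
\end{theoremletter}

\begin{corollaryletter}\label{corD}
Let $G$ be a lcsc unimodular group with $\beta^n_{(2)}(G) > 0$, where $n \geq 1$.
\begin{enumerate}
\item There are a compact set $K \subset G$ and $c > 0$ such that $|AKB| \geq c\,|A|^{1/n}\,|B|$ for all compact sets $A,B \subset G$. In particular, $|A^3| \geq c\,|A|^{1+1/n}$ whenever $K \subset A$.
\item If $H_0,\ldots,H_n$ are closed amenable unimodular subgroups, then $\bigcap_i g_i H_i g_i^{-1}$ is compact for a nonnegligible set of $(g_0,\ldots,g_n) \in G^{n+1}$.
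\item If $\pi$ is tempered and $g_k \to \infty$ in $G$, then $\pi(g_k)$ does not converge strongly to a unitary.
\item If $G$ is countable and $G \actson \Om$ is an amenable nonsingular action, for instance on a Poisson boundary, then $\Om^{2n+2}$ has a dissipative part. That is, there is a nonnegligible $U \subset \Om^{2n+2}$ such that every point lies in $gU$ for only finitely many $g \in G$.
\end{enumerate}
\end{corollaryletter}

Statement 2 contains the vanishing theorem \cite[Corollary E]{KPV15}. Statements 2 and 3 extend \cite[Corollary 1.5 and Theorem 4.4]{BFS14}, the latter from quasi-regular representations of countable groups to all tempered representations.

One motivation for this work is the problem, raised by Popa and Vaes \cite{PV14}, whether a nonzero $L^2$-Betti number forces uniqueness of Cartan subalgebras in all crossed products by free ergodic pmp actions. We do not solve that problem. Theorem \ref{thmA} does give the following constraint, in every degree and without any approximation property.

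\begin{corollaryletter}\label{corE}
Let $\Gamma$ be a countably infinite icc group with a nonzero $L^2$-Betti number. Let $\Gamma \actson X$ be a weakly mixing pmp action, where $X$ may be a point, and put $M := L^\infty(X) \rtimes \Gamma$. If $B \subset M$ is a regular abelian von Neumann subalgebra, then
$$\lim_{g \to \infty} \|E_B(a u_g b)\|_2 = 0 \quad\text{for all}\;\; a,b \in M \; .$$
In particular, let $\Lambda < \Gamma$ be a subgroup whose conjugation action on $\Gamma - \{e\}$ has only infinite orbits. Then $\C 1$ is the only regular abelian subalgebra of $L\Gamma$ normalized by $\Lambda$.
\end{corollaryletter}

\section{\boldmath $L^2$-Betti numbers and invariant random point sets}

\subsection{Intensity and dimension}

Let $G \actson (X,\mu)$ be a pmp action. An \emph{invariant family} over $X$ is a standard Borel $G$-space $I$, with an equivariant Borel map $I \to X$ having countable fibers $I_x$, that admits an equivariant Borel map $q : I \to G$. We call $q$ a \emph{position map}. For a $G$-invariant Borel function $\varphi \geq 0$ on $I$, and a Borel set $O \subset G$ with $0 < |O| < \infty$, put
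$$\Int(\varphi) := \frac{1}{|O|} \int_X \sum_{u \in I_x} 1_O(q(u)) \, \varphi(u) \; d\mu(x) \; .$$
This depends neither on $O$ nor on $q$, which is the usual mass transport principle. Indeed, given $O'$ and $q'$, invariance of $\mu$ shows for every $k \in G$ that
$$\int_X \sum_u 1_O(q(u)) 1_{O'}(k q'(u)) \varphi(u) \, d\mu = \int_X \sum_u 1_O(k^{-1} q(u)) 1_{O'}(q'(u)) \varphi(u) \, d\mu \; ,$$
and it suffices to integrate over $k$ and use unimodularity.

We call $\Int(I) := \Int(1)$ the \emph{intensity} of $I$. If $I \to J$ is an equivariant Borel surjection of invariant families over $X$, then $\Int(J) \leq \Int(I)$, as one sees by pulling back a position map of $J$.

For an equivariant Borel field of closed subspaces $H_x \subset \ell^2(I_x)$, with orthogonal projections $P_x$, we define $\dim H := \Int(u \mapsto \|P_x \delta_u\|^2)$. The same definition applies when $G$ permutes the basis vectors only up to sign, as it does for oriented simplices. The dimension does not change when we pull back to a pmp extension of $X$.

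If $T_x : \ell^2(I_x) \to \ell^2(J_x)$ is an equivariant Borel field of bounded operators, then
\begin{equation}\label{eq.rank}
\dim \overline{\operatorname{Im} T} \leq \Int(I) \; .
\end{equation}
To see this, let $v$ be the polar part of $T$ and consider the function $(u,u') \mapsto |\langle v\delta_u,\delta_{u'}\rangle|^2$ on the family of pairs. Using the position of $u'$, its intensity equals the left hand side. Using the position of $u$, it is at most the right hand side.

\subsection{The point set of a cross section}

By \cite[Remark 1.1 and Theorem 4.2]{KPV15}, we can fix a free ergodic pmp action $G \actson (X,\mu)$ with a cocompact cross section $Y \subset X$. So the action map is injective on $\mathcal{U} \times Y$ for some neighborhood $\mathcal{U}$ of $e$. Also, there are a compact set $K_0 \subset G$ and a Borel map $\rho : X \to K_0$ with $\rho(x)^{-1} x \in Y$ for all $x$. Define
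$$P_x := \{g \in G \mid g^{-1} x \in Y\} \quad\text{and}\quad r_x : G \to P_x : r_x(g) = g \, \rho(g^{-1}x) \; .$$
Then $P_{hx} = hP_x$, $r_{hx}(hg) = h r_x(g)$ and $r_x(g) \in gK_0$. Distinct $g,g' \in P_x$ satisfy $g^{-1}g' \notin \mathcal{U}$. Hence, for every compact $Q \subset G$, the cardinality of $P_x \cap gQ$ is bounded uniformly in $x$ and $g$. Using a Borel linear order on $Y$, we choose in every nonempty finite subset $\sigma \subset P_x$ a point $v(\sigma) \in \sigma$, in a Borel and equivariant way.

Let $Q$ run through an increasing sequence of compact symmetric neighborhoods of $e$ whose interiors cover $G$. Let $\Sigma^Q_x$ be the simplicial complex consisting of the nonempty finite sets $\sigma \subset P_x$ with $\sigma^{-1}\sigma \subset Q$. In the Hilbert space of oriented $\ell^2$-$n$-chains of $\Sigma^Q_x$, denote by $Z^Q_x$ the space of cycles and by $B^Q_x$ the closure of the space of boundaries. For $Q \subset Q'$, let $H^{Q,Q'}_x$ be the closure of the orthogonal projection of $Z^Q_x$ onto $(B^{Q'}_x)^\perp$.

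\begin{proposition}\label{prop.betti}
We have $\beta^n_{(2)}(G) = \sup_Q \inf_{Q' \supset Q} \dim H^{Q,Q'}$.
\end{proposition}
\begin{proof}
Let $\cR$ be the cross section equivalence relation on $Y$ and $\nu$ its canonical invariant probability measure. By \cite[Theorem A]{KPV15}, we have $\beta^n_{(2)}(G) = \operatorname{covol}(Y)^{-1} \beta_n^{(2)}(\cR)$.

For $y \in Y$, the map $g \mapsto g^{-1}y$ identifies $P_y$ with the $\cR$-class of $y$. The $\Sigma^Q$ thus become uniformly locally bounded $\cR$-simplicial complexes. They exhaust the full simplex on each class, which is contractible. The space $H^{Q,Q'}_y$ is the closed image of the reduced $\ell^2$-homology of $\Sigma^Q_y$ in that of $\Sigma^{Q'}_y$. So \cite[Proposition 3.9 and D\'efinition 3.14]{Ga02} give
$$\beta_n^{(2)}(\cR) = \sup_Q \inf_{Q' \supset Q} \int_Y \; \sum_{\sigma \,:\, v(\sigma) = e} \bigl\|\operatorname{proj}_{H^{Q,Q'}_y} \delta_\sigma\bigr\|^2 \; d\nu(y) \; .$$
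By \cite[Proposition 4.3(2)]{KPV15}, every Borel function $f \geq 0$ satisfies
$$\int_X \sum_{g \in P_x} f(g,g^{-1}x) \, d\mu(x) = \operatorname{covol}(Y)^{-1} \int_G \int_Y f(g,y) \, d\nu(y) \, dg \; .$$
Taking $v$ as the position map, the integral in the formula for $\beta_n^{(2)}(\cR)$ therefore equals $\operatorname{covol}(Y) \dim H^{Q,Q'}$.
\end{proof}

\subsection{Moving barycenters~: a lower bound}

From now on we assume that $\beta^n_{(2)}(G) > 0$. We fix $Q$ and $b > 0$ such that $\dim H^{Q,Q'} \geq b$ for all $Q' \supset Q$. A \emph{flag} is a chain $\sigma_0 \subset \cdots \subset \sigma_n$ of simplices of $\Sigma^Q_x$ with $\dim \sigma_i = i$. The flags form an invariant family of finite intensity $d$.

\begin{lemma}\label{lem.flags}
Let $X' \to X$ be a pmp extension and let $K_1 \subset G$ be compact. Assume that over $X'$ we have assigned to every simplex $\sigma \in \Sigma^Q_x$ of dimension at most $n$ a point $T\sigma \in P_x \cap \sigma K_1$, in a Borel and equivariant way. Let $\Theta$ be the family of $(n+1)$-element sets of the form $\{T\sigma_0,\ldots,T\sigma_n\}$, where $\sigma_0 \subset \cdots \subset \sigma_n$ is a flag. Then $\Int(\Theta) \geq b$.
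\end{lemma}
\begin{proof}
We may assume that $e \in K_1$. Take $Q' \supset K_1^{-1} Q K_1$. We view oriented $k$-chains as elements of $\bigwedge^{k+1} \C[P_x]$, for $k \geq -1$, so that $\partial(g \wedge z) = z - g \wedge \partial z$. In degree $-1$, put $\Phi = \operatorname{id}$ and $\Psi = 0$. On the oriented simplices of $\Sigma^Q_x$ of dimension $0,\ldots,n$, define inductively
$$\Phi\sigma := T\sigma \wedge \Phi\partial\sigma \quad\text{and}\quad \Psi\sigma := T\sigma \wedge (\sigma - \Phi\sigma - \Psi\partial\sigma) \; .$$
By induction, both chains that are coned off are cycles, and we get $\partial\Phi = \Phi\partial$ and $\partial\Psi + \Psi\partial = \operatorname{id} - \Phi$. In degree $n$, the chain $\Phi\sigma$ is a sum of terms $\pm T\sigma_n \wedge \cdots \wedge T\sigma_0$ indexed by flags. So it is supported on $\Theta$.

The $\ell^1$-norms of $\Phi\sigma$ and $\Psi\sigma$ are bounded in terms of $n$, and all vertices occurring in these chains lie in $\sigma K_1$. So they are chains of $\Sigma^{Q'}_x$, and a given simplex occurs in them for a bounded number of $\sigma$. Hence $\Phi$ and $\Psi$ extend to bounded operators on $\ell^2$-chains.

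For $z \in Z^Q_x$, we find that $z - \Phi z = \partial\Psi z \in B^{Q'}_x$ and $\Phi z \in \ell^2(\Theta)$. Therefore $H^{Q,Q'}$ lies in the closure of the projection of $\ell^2(\Theta)$ onto $(B^{Q'})^\perp$. By \eqref{eq.rank}, we get $b \leq \dim H^{Q,Q'} \leq \Int(\Theta)$.
\end{proof}

It is essential for what follows that $b$ does not depend on $K_1$.

\section{Orbit spaces of amenable actions}

\subsection{Translation actions}

A \emph{translation action} is a space $\Om = G \times Z$, with a measure $m = dg \times \zeta$, on which $G$ acts by left translation in the first variable. If $m(W) < \infty$, unimodularity shows that $N_W(g,z)$ is the Haar measure of the section $W_z \subset G$. So
\begin{equation}\label{eq.ov}
\ov(W) = \int_Z \min(1,|W_z|) \; d\zeta(z) \; .
\end{equation}
A product of translation actions $G \times Z_i$, $i=0,\ldots,n$, is again a translation action. Its transversal $Z$ consists of the tuples whose $0$-th $G$-coordinate equals $e$, with the product measure in the remaining coordinates.

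Fix a compact neighborhood $V$ of $e$ and $L > 0$ with $(n+1)\,d\,e^{-L} \leq b/2$. Put
$$K := V^{-1}Q \quad\text{and}\quad c := \frac{b \, \min(1,|V|)}{2\,(2L)^{n+1}} \; .$$

\begin{proposition}\label{prop.translation}
With these $K$ and $c$, inequality \eqref{eq.main} holds for translation actions.
\end{proposition}
\begin{proof}
Write $\Om_i = G \times Z_i$ and $U' = U_0' \times \cdots \times U_n'$. We may assume that $m_i(U_i) > 0$ for all $i$. Replacing $Z_i$ by $Z_i \times [0,1]$ changes neither side of \eqref{eq.main}, so we may also assume that $Z_i$ is an interval with the Lebesgue measure. Choose a compact set $K_2 \subset G$ such that $A_i := U_i \cap (K_2 \times Z_i)$ has measure at least $m_i(U_i)/2$ for all $i$. Put $s_i := L/m_i(A_i)$.

Let $\Pi_i \subset \Om_i$ be Poisson point processes with intensity measure $s_i m_i$, independent of each other and of $x \in X$. Their laws are $G$-invariant. So the space $X'$ of all $(x,\Pi_0,\ldots,\Pi_n)$ is a pmp extension of $X$.

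Let $\sigma \in \Sigma^Q_x$ have dimension $i \leq n$. The set $\Pi_i \cap v(\sigma)A_i$ is a.s.\ finite. Call $\sigma$ \emph{good} if this set is nonempty. In that case, let $p(\sigma) = (g,z)$ be the element $p$ of this set for which $v(\sigma)^{-1}p$ is least in a fixed Borel linear order, and put $T\sigma := r_x(g)$. If $\sigma$ is not good, put $T\sigma := v(\sigma)$. Lemma \ref{lem.flags} applies with $K_1 = K_2K_0 \cup \{e\}$, so that $\Int(\Theta) \geq b$.

Given $x$, each simplex fails to be good with probability $e^{-L}$. So the flags containing a simplex that is not good have intensity at most $(n+1)\,d\,e^{-L} \leq b/2$.

Now take a flag of good simplices and put $p := (p(\sigma_0),\ldots,p(\sigma_n))$. All $v(\sigma_i)$ belong to $\sigma_n$, so that $v(\sigma_i) \in v(\sigma_0)Q$. For every $g \in v(\sigma_0)V$, we get
$$g^{-1}p(\sigma_i) \in V^{-1}QA_i \subset U_i' \quad\text{for all}\;\; i \; .$$
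Thus $p$ belongs to the invariant family
$$J := \{p \in \Pi_0 \times \cdots \times \Pi_n \mid N_{U'}(p) \geq |V|\} \; .$$
The set $\{T\sigma_0,\ldots,T\sigma_n\}$ is an equivariant function of $(x,p)$. It follows that $\Int(\Theta) \leq b/2 + \Int(J)$, and hence $\Int(J) \geq b/2$.

Write $\Om_0 \times \cdots \times \Om_n = G \times Z$ as above and use the $G$-coordinate as the position map of $J$. By independence, the expected number of points of $\Pi_0 \times \cdots \times \Pi_n$ in a Borel set is $s_0 \cdots s_n$ times its measure. Using \eqref{eq.ov}, we conclude that
$$\frac{b}{2} \leq \Int(J) = s_0 \cdots s_n \; \zeta(\{z \in Z \mid |U'_z| \geq |V|\}) \leq \frac{s_0 \cdots s_n}{\min(1,|V|)} \, \ov(U') \; .$$
Since $s_i \leq 2L/m_i(U_i)$, the proposition is proven.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

We keep the same $K$ and $c$. Put $\widehat{\Om}_i := \Om_i \times G \times (0,\infty)$, with the product measure $\widehat{m}_i$ and the action $x(\om,g,t) = (x\om,xg,t)$. The map $(\om,g,t) \mapsto (g,(g^{-1}\om,t))$ shows that this is a translation action. We denote by $\widehat{U}$ the preimage of a set $U$ under the projection that forgets $g$ and $t$.

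Take functions $f_j$ on $\Om_i \times G$ as in \eqref{eq.reiter} and put
$$S_i := \{(\om,g,t) \in \widehat{\Om}_i \mid t < f_j(\om,g)\} \; .$$
We suppress the index $j$, and limits are taken as $j \to \infty$. Every fiber of $S_i$ over $\Om_i$ has measure $1$. By \eqref{eq.reiter}, we have for every compact $C \subset G$ that
\begin{equation}\label{eq.almost}
\int_C \widehat{m}_i\bigl(\widehat{U}_i' \cap (xS_i \,\triangle\, S_i)\bigr) \; dx \to 0 \; .
\end{equation}
Define
\begin{align*}
W_i &:= \bigl\{p \in \widehat{U}_i \cap S_i \;\big|\; |\{x \in V \mid p \in xS_i\}| \geq |V|/2 \bigr\} \; , \\
W_i' &:= (\widehat{U}_i' \cap S_i) \cup \bigl\{p \in \widehat{U}_i' \;\big|\; |\{x \in KV \mid p \in xS_i\}| \geq |V|/2 \bigr\} \; .
\end{align*}
Then $KW_i \subset W_i'$. By \eqref{eq.almost} and Markov's inequality, $\widehat{m}_i(W_i) \to m_i(U_i)$ and $\widehat{m}_i(W_i' - S_i) \to 0$.

Denote by $U'$, $W'$, $S$, $m$ and $\widehat{m}$ the products over $i$. Then $\widehat{U}' \cap S \subset W' \subset \widehat{U}'$ and $\widehat{m}(W' - S) \to 0$. By Proposition \ref{prop.translation},
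\begin{equation}\label{eq.lower}
\liminf \ov(W') \geq c \; m_0(U_0) \cdots m_n(U_n) \; .
\end{equation}

Fix a compact set $C \subset G$. Put $N^C(\om) := |\{x \in C \mid \om \in xU'\}|$ and $\delta(p) := |\{x \in C \mid p \notin xS\}|$. When $p$ lies over $\om$, we have $N_{W'}(p) \geq N^C(\om) - \delta(p)$. By \eqref{eq.almost}, the integral of $\delta$ over $\widehat{U}' \cap S$ tends to $0$. The function $t \mapsto 1/\max(1,t)$ is nonincreasing and $1$-Lipschitz, and the fibers of $S$ have measure $1$. So,
$$\limsup \ov(W') \leq \int_{U'} \frac{dm}{\max(1,N^C)} \; .$$
As $C$ increases to $G$, the right hand side decreases to $\ov(U')$. Together with \eqref{eq.lower}, this proves \eqref{eq.main}.

For the last statement, take $A \subset \Om_i$ with $0 < m_i(A) < \infty$. The functions $u := \int_V 1_{xA}\,dx$ and $u' := \int_{KV} 1_{xA}\,dx$ are nonzero and integrable, and $u'(k\om) \geq u(\om)$ for all $k \in K$. For small $\eps > 0$, the sets $U_i := \{u > \eps\}$ and $U_i' := \{u' > \eps\}$ have finite positive measure and satisfy $KU_i \subset U_i'$. By \eqref{eq.main}, the product action is not conservative. \hfill\qedsymbol

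\section{Integrable coefficients and tempered representations}

\subsection{Proof of Theorem \ref{thmC}}

Put $D := KV$ and define $\theta$ by $3\theta = c\,(|V|/|D|)^{n+1}$.

By \cite[Theorem B.9]{Zi84}, we may take the Radon--Nikodym cocycles $j_i(x,\om) = \frac{d(m_i \circ x)}{dm_i}(\om)$ to be strict Borel cocycles. Then $(x \cdot f)(\om) = j_i(x^{-1},\om) f(x^{-1}\om)$ is defined pointwise for Borel functions $f$. The Maharam extension is the space $\Om_i \times (0,\infty)$, with the measure $m_i \times \Leb$ and the action $x(\om,t) = (x\om,t/j_i(x,\om))$. It is measure preserving and amenable. An element $x \in G$ maps the subgraph $\{(\om,t) \mid t < f(\om)\}$ of $f$ onto the subgraph of $x \cdot f$.

Write $(\Om,m)$ for the product of the $(\Om_i,m_i)$.

\medskip
{\bf Step 1. Choice of $E$.} Let $U_i$ be the subgraph of $|D|^{-1}\int_V x \cdot \mu_i\,dx$ and let $U_i'$ be the subgraph of $w_i$. These sets have measure $|V|/|D|$ and $1$ respectively, and $KU_i \subset U_i'$. By Theorem \ref{thmB}, the product $U' \subset \Om \times (0,\infty)^{n+1}$ satisfies $\ov(U') \geq 3\theta$. Since $U'$ has measure $1$, the set
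$$W := \{p \in U' \mid N_{U'}(p) \leq 1/\theta\}$$
has measure at least $2\theta$. Since $N_{U'}$ is invariant, we have $N_W \leq 1/\theta$ everywhere.

Denote by $W_\om \subset \prod_i (0,w_i(\om_i))$ the section of $W$ over $\om \in \Om$ and put
$$E := \{\om \in \Om \mid 0 < w_i(\om_i) < \infty \;\text{for all}\; i, \;\; \Leb(W_\om) \geq \theta\, w(\om)\} \; .$$
Then $2\theta \leq \int_\Om \Leb(W_\om)\,dm \leq \int_E w + \theta$, so that $\int_E w \geq \theta$. With $F = 1_E\sqrt{w}$, we have
$$a(x) := \langle \kappa(x)F,F \rangle = \int_{E \cap xE} \sqrt{w \; (x \cdot w)} \; dm \; .$$

{\bf Step 2. Counting returns.} For $\ell \in \Z^{n+1}$, let $S_\ell$ be the set of $(x,\om) \in G \times \Om$ such that $\om \in E \cap xE$ and
$$2^{\ell_i - 1} \leq \frac{(x \cdot w_i)(\om_i)}{w_i(\om_i)} \leq 2^{\ell_i} \quad\text{for all}\;\; i \; .$$
We claim that for all $\om$ and $\ell$,
\begin{equation}\label{eq.returns}
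|\{x \in G \mid (x,\om) \in S_\ell\}| \leq R := 2^{n+1}\theta^{-2} \; .
\end{equation}
Fix $\om \in E$ and consider the box $O := \prod_i (0,2^{\ell_i}w_i(\om_i))$. Assume that $(x,\om) \in S_\ell$. The section $(xW)_\om$ is contained in $\prod_i (0,(x \cdot w_i)(\om_i))$, and hence in $O$. Because $\om \in xE$, its measure is at least $\theta\,(x \cdot w)(\om) \geq \theta\,2^{-n-1}\Leb(O)$. On the other hand,
$$\int_G \Leb((xW)_\om \cap O)\,dx = \int_O N_W(\om,t)\,dt \leq \theta^{-1}\Leb(O) \; .$$
So \eqref{eq.returns} follows.

\medskip
{\bf Step 3. Interpolation.} Put $a_\ell(x) := \int_\Om 1_{S_\ell}(x,\om)\sqrt{w\;(x \cdot w)}\;dm$, so that $a \leq \sum_\ell a_\ell$. By \eqref{eq.returns},
$$\|a_\ell\|_1 \leq R \; 2^{(\ell_0 + \cdots + \ell_n)/2} \; .$$
A change of variables gives $a_\ell(x^{-1}) = a_{\ell'}(x)$, where $\ell_i' = 1 - \ell_i$. By unimodularity, $\|a_\ell\|_1 = \|a_{\ell'}\|_1$. One of $\ell$, $\ell'$ has coordinate sum at most $(n+1)/2$. Hence
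$$\|a_\ell\|_1 \leq R' := 2^{(n+1)/4} R \quad\text{for all}\;\; \ell \; .$$

On $S_\ell$, the factor $\sqrt{w_i\;(x \cdot w_i)}$ is at most $2^{\ell_i/2} w_i$, and also at most $2^{(1-\ell_i)/2}\,x \cdot w_i$. We use the first bound when $\ell_i \leq 0$ and the second when $\ell_i > 0$. Since $w_i$ and $x \cdot w_i$ have integral $1$, we get $\|a_\ell\|_\infty \leq \prod_i 2^{(1-|\ell_i|)/2}$. So, for every $p > 1$,
$$\|a\|_p \leq \sum_\ell \|a_\ell\|_1^{1/p}\,\|a_\ell\|_\infty^{1-1/p} \leq (R')^{1/p} \Bigl(\sum_{k \in \Z} 2^{(1-|k|)(p-1)/(2p)}\Bigr)^{n+1} =: C_p \; .$$
This constant is finite and depends neither on the actions nor on the $\mu_i$. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{thmA}}

The following standard lemma says that disjointness from $\lambda$ is witnessed on compact subsets of $G$.

\begin{lemma}\label{lem.disjoint}
Let $\pi$ be a representation that is disjoint from $\lambda$, let $v$ be a vector in its Hilbert space and let $\eps > 0$. There exists $h \in C_c(G)$ with $\|\lambda(h)\| \leq 1$, $\|h\|_2 < \eps$ and $\|\pi(h)v - v\| < \eps$.
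\end{lemma}
\begin{proof}
By disjointness, $1 \oplus 0$ belongs to $(\pi \oplus \lambda)(G)''$. The Kaplansky density theorem gives a net $k_j \in C_c(G)$ with $\|\lambda(k_j)\| \leq 1$ such that $\pi(k_j) \to 1$ and $\lambda(k_j) \to 0$ strongly. Take $f \in C_c(G)$ with $\|f\|_1 \leq 1$ and $\|\pi(f)v - v\| < \eps$. Since $\|k_j * f\|_2 = \|\lambda(k_j)f\|_2 \to 0$, we can take $h = k_j * f$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $D$, $\theta$ and $C_2$ as in Theorem \ref{thmC}. Choose $\eps > 0$ with $\eps + \sqrt{\eps\,C_2} < \theta$. We equip $D$ with the normalized Haar measure, denoted by $dy$.

Assume that $\pi_0 \ot \cdots \ot \pi_n$, acting on $\mathcal{H}$, is disjoint from $\lambda$. Then so is its multiple $\pi$ on $L^2(D^{n+1},\mathcal{H})$. Choose unit vectors $v_i$ for the $\pi_i$ and define the unit vector $v \in L^2(D^{n+1},\mathcal{H})$ by $v(y) := \pi_0(y_0)v_0 \ot \cdots \ot \pi_n(y_n)v_n$. Then
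\begin{equation}\label{eq.coeff1}
\langle \pi(x)v,v \rangle = \prod_{i=0}^n \int_D \langle \pi_i(y^{-1}xy)v_i,v_i \rangle \; dy \; .
\end{equation}
Take $h$ as in Lemma \ref{lem.disjoint}. Note that $\|h * h^*\|_2 \leq \|\lambda(h)\|\,\|h^*\|_2 < \eps$.

Given unit vectors $\xi_i \in L^2(G,\ell^2)$, we put $\mathcal{K} := L^2(D^{n+1},(\ell^2)^{\ot(n+1)})$ and define the unit vector $\eta \in L^2(G^{n+1},\mathcal{K})$ by
$$\eta(g)(y) := \xi_0(y_0^{-1}g_0) \ot \cdots \ot \xi_n(y_n^{-1}g_n) \; .$$
Let $\gamma$ be the representation of $G$ on $L^2(G^{n+1},\mathcal{K})$ by diagonal left translation. Then
\begin{equation}\label{eq.coeff2}
\langle \gamma(x)\eta,\eta \rangle = \prod_{i=0}^n \int_D \langle (\lambda(y^{-1}xy) \ot 1)\xi_i,\xi_i \rangle \; dy \; .
\end{equation}
Since the $\pi_i$ are tempered, we can choose the $\xi_i$ so that \eqref{eq.coeff2} is arbitrarily close to \eqref{eq.coeff1}, uniformly on any given compact set. Since $h$ has compact support, we can thus fix the $\xi_i$ such that $\|\gamma(h)\eta - \eta\| < \eps$.

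We apply Theorem \ref{thmC} to $\Om_i = G$ and $\mu_i(g) = \|\xi_i(g)\|^2$, and obtain $w$, $E$ and $F$. By construction, $\|\eta(g)\|^2 = w(g)$. So the vector $\eta' := 1_E\,\eta$ satisfies
$$\|\eta'\| \leq 1 \; , \quad \langle \eta,\eta' \rangle \geq \theta \quad\text{and}\quad |\langle \gamma(x)\eta',\eta' \rangle| \leq \langle \kappa(x)F,F \rangle \;\;\text{for all}\;\; x \in G \; .$$
By the Cauchy--Schwarz inequality in $L^2(G)$,
$$\|\gamma(h)^*\eta'\|^2 = \int_G (h * h^*)(x)\,\langle \gamma(x)\eta',\eta' \rangle\;dx \leq \eps\,C_2 \; .$$
We arrive at the contradiction
\[
\theta \leq \langle \eta,\eta' \rangle \leq \eps + |\langle \eta,\gamma(h)^*\eta' \rangle| \leq \eps + \sqrt{\eps\,C_2} < \theta \; . \qedhere
\]
\end{proof}

\subsection{Proof of Corollary \ref{corD}}

1. Apply Theorem \ref{thmB} to $\Om_i = G$, with $U_0 = A^{-1}$, $U_1 = \cdots = U_n = B$ and $U_i' = KU_i$. If the orbit of $(e,h_1,\ldots,h_n)$ meets $U_0' \times \cdots \times U_n'$, then all $h_i$ belong to $AK^{-1}KB$. So \eqref{eq.ov} gives
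$$|AK^{-1}KB|^n \geq \ov(U_0' \times \cdots \times U_n') \geq c\,|A|\,|B|^n \; .$$
The statement follows, with the compact set $K^{-1}K$ and the constant $c^{1/n}$.

\medskip
2. The actions $G \actson G/H_i$ are amenable and measure preserving. Assume that a.e.\ point $\om$ of their product has a noncompact stabilizer, and let $U$ have finite measure. The set $\{g \mid \om \in gU\}$ is left invariant under the stabilizer of $\om$. Since the coefficients of $\lambda$ vanish at infinity, we get that $N_U(\om) \in \{0,\infty\}$ for a.e.\ $\om$.

The set $U_0 := \{\om \in U \mid N_U(\om) = 0\}$ satisfies $\int_G m(U_0 \cap gU_0)\,dg = 0$. The integrand is continuous, so $U_0$ is negligible. Hence the product action is conservative, contradicting Theorem \ref{thmB}.

\medskip
3. By Theorem \ref{thmA}, the operators $\pi(g_k)^{\ot(n+1)}$ tend weakly to $0$ on a nonzero invariant subspace. So they do not converge strongly to a unitary.

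\medskip
4. Take $F \in L^2(\Om^{n+1})$ as in Theorem \ref{thmC} and put $f := (F \ot F)^2$. Then
$$\int \sum_{x \in G} \sqrt{f\;(x \cdot f)} = \sum_{x \in G} \langle \kappa(x)F,F \rangle^2 < \infty \; .$$
So $\sum_x \sqrt{(x \cdot f)(\om)} < \infty$ for a.e.\ $\om$ with $f(\om) > 0$. Let $U$ be the set of $\om$ for which this sum is finite and $f(\om) = \max_x (x \cdot f)(\om) > 0$. The translates of $U$ cover $\{f > 0\}$ up to a null set, so $U$ is nonnegligible. If $\om \in gU$, then $x \mapsto (x \cdot f)(\om)$ tends to $0$ at infinity and attains its positive maximum at $g$. This holds for only finitely many $g$. \hfill\qedsymbol

\subsection{Proof of Corollary \ref{corE}}

Take $n$ with $\beta^n_{(2)}(\Gamma) > 0$ and write $B = L^\infty(T)$. Disintegrate $L^2(M) = \int_T^\oplus \mathcal{H}_t\,dt$ with respect to the right action of $B$. The left action of the separable algebra $C^*_r(\Gamma)$ disintegrates accordingly, giving tempered representations $\pi_t$ for a.e.\ $t$.

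For $t \in T^{n+1}$, put $\pi_t := \pi_{t_0} \ot \cdots \ot \pi_{t_n}$. Let $P_t$ be the projection onto the largest subrepresentation of $\pi_t$ that embeds in a multiple of $\lambda$. On the range of $P_t$, the representation extends normally to $L\Gamma$. On the complement, Lemma \ref{lem.disjoint} applies. Therefore
$$\|P_t\xi\| = \sup_{\eps > 0} \; \inf \bigl\{ \|\xi - \pi_t(h)\xi\| \;\big|\; h \in \mathbb{Q}(i)[\Gamma], \; \|\lambda(h)\| \leq 1, \; \|h\|_2 < \eps \bigr\} \; ,$$
which shows that $t \mapsto P_t$ is measurable. Put $P := \int^\oplus P_t\,dt$. By Theorem \ref{thmA}, $P \neq 0$.

If $u_0,\ldots,u_n$ normalize $B$, then right multiplication by $u_0 \ot \cdots \ot u_n$ disintegrates into unitary equivalences between the $\pi_t$. So it commutes with $P$. Since $B$ is regular, it follows that $P \in M^{\ot(n+1)}$. Also, $P$ commutes with $u_g \ot \cdots \ot u_g$ for all $g \in \Gamma$. Because $\Gamma$ is icc, we get that $P \in L^\infty(X^{n+1})$. Weak mixing then gives $P = 1$.

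So for a.e.\ $t \in T^{n+1}$, all coefficients of $\pi_t$ vanish at infinity. One of them is $g \mapsto \prod_i E_B(a u_g b)(t_i)$. By dominated convergence, $\|E_B(a u_g b)\|_2^{2n+2} \to 0$.

Finally, if $\Lambda$ normalizes $B \subset L\Gamma$, then $g \mapsto \|E_B(u_g)\|_2$ is invariant under conjugation by $\Lambda$. It therefore vanishes on $\Gamma - \{e\}$, so that $B = \C 1$. \hfill\qedsymbol

\appendix
\section{The number of tensor factors}

For $n=1$, one factor does not suffice in Theorem \ref{thmA}: the tempered representation $\ell^2(\F_2/\Z)$ of the free group is disjoint from $\lambda$. For $n = 2$, two factors do not suffice, in contrast with the case of simple Lie groups.

\begin{proposition}
There exists a countable group $\Gamma$ with $\beta^2_{(2)}(\Gamma) \geq 1$ and with two tempered representations whose tensor product is disjoint from $\lambda$.
\end{proposition}
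\begin{proof}
We construct increasing sequences of countable groups $\Gamma_k$ and amenable subgroups $A_k,B_k < \Gamma_k$. Put $\Gamma_0 = \F_2 \times \F_2$ and $A_0 = B_0 = \{e\}$.

Given the $k$-th stage, let $\mathcal{G}$ be the complete bipartite graph on $\Gamma_k/A_k \sqcup \Gamma_k/B_k$, with base vertices $\alpha = eA_k$ and $\beta = eB_k$. Let $N$ be the group with one generator $t_s$ for each edge $s$ of $\mathcal{G}$, and with the relations $[t_s,t_{s'}] = e$ whenever $s$ and $s'$ share a vertex. For every vertex $v$, the subgroup $N_v := \langle t_s \mid v \in s \rangle$ is free abelian on these generators. The group $\Gamma_k$ acts on $N$ by permuting the generators. Put
$$\Gamma_{k+1} := N \rtimes \Gamma_k \; , \quad A_{k+1} := N_\alpha \rtimes A_k \; , \quad B_{k+1} := N_\beta \rtimes B_k \; .$$

Denote the unions by $\Gamma$, $A$ and $B$. Then $A$ and $B$ are amenable, so that $\ell^2(\Gamma/A)$ and $\ell^2(\Gamma/B)$ are tempered. For $g \in \Gamma_k$, the group $A \cap gBg^{-1}$ contains $t_{\{\alpha,g\beta\}}$. So all stabilizers of $\Gamma \actson \Gamma/A \times \Gamma/B$ are infinite, and $\ell^2(\Gamma/A) \ot \ell^2(\Gamma/B)$ is disjoint from $\lambda$.

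It remains to estimate $\beta^2_{(2)}(\Gamma)$. Consider the $2$-complex $\mathcal{D}$ whose triangles are the chains $\{x\} \subset x\langle t_s \rangle \subset xN_v$, with $x \in N$ and $v \in s$. It is the development of a simple complex of groups over the cone on $\mathcal{G}$, whose direct limit is $N$. So it is simply connected, see \cite[Chapter II.12]{BH99}. Its vertex links are as follows.
\begin{itemize}
\item The link of $\{x\}$ is the barycentric subdivision of $\mathcal{G}$, of girth at least $8$.
\item The link of $x\langle t_s \rangle$ is a complete bipartite graph, of girth at least $4$.
\item The link of $xN_v$ is the incidence graph of the points and the coordinate lines of a free abelian group, of girth at least $8$.
\end{itemize}
Give every triangle the Euclidean metric with angles $\pi/4$, $\pi/2$ and $\pi/4$ at these vertices. By the link condition and the Cartan--Hadamard theorem \cite[Chapters II.4 and II.5]{BH99}, $\mathcal{D}$ is contractible.

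The group $\Gamma_{k+1}$ acts on $\mathcal{D}$ and preserves the types of the vertices. The vertices $\{x\}$ form one orbit, with stabilizer $\Gamma_k$. All other cells have an amenable stabilizer $S$, so that $\dim_{L\Gamma} H_q(S,L\Gamma) = 0$ for $q \geq 1$, by \cite[Theorems 6.29 and 6.37]{Lu02}. In the equivariant homology spectral sequence \cite[Section VII.7]{Br82}, the terms $E^1_{1,2}$ and $E^1_{2,1}$ thus have dimension zero, while $E^1_{3,0} = 0$. Hence the kernel of $H_2(\Gamma_k,L\Gamma) \to H_2(\Gamma_{k+1},L\Gamma)$ has dimension zero.

Homology commutes with increasing unions. So the kernel of $H_2(\Gamma_0,L\Gamma) \to H_2(\Gamma,L\Gamma)$ is an increasing union of modules of dimension zero, and has dimension zero itself. We conclude that $\beta^2_{(2)}(\Gamma) \geq \beta^2_{(2)}(\F_2 \times \F_2) = 1$.
\end{proof}

\end{document}
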